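\documentclass[a4paper,10pt]{scrartcl}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Coul}{\mathtt{Coul}}
\newcommand{\HU}{\mathtt{HU}_{\mathrm I}}
\newcommand{\DLR}{\mathtt{DLR}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Hyperuniformity, tail triviality, and Gaussian charge fluctuations for the two-dimensional one-component plasma at every temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}
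\maketitle

\begin{abstract}
We prove that the charge fluctuations of the two-dimensional one-component plasma are Gaussian at every positive temperature. In any ergodic Gibbs state of finite Coulomb energy, the number of particles in a disk of radius $R$, centered and divided by $\sqrt R$, converges to a non-degenerate normal law. The charges of several domains converge jointly, with a covariance carried by their common boundaries. In a general Gibbs state, in particular in every bulk limit point of the finite system, the same holds given the ergodic component. This is the picture of Martin--Yalcin and Lebowitz, without their clustering assumptions.

The proof rests on a central limit theorem for all class I hyperuniform point processes in dimension $d\ge2$: given the tail $\sigma$-field, the number of points in a large ball is asymptotically normal. The curvature of the boundary takes the place of a mixing rate. For the plasma, the spectral form of finite Coulomb energy used by Huesmann and Lebl\'e then shows that the tail contains only invariant events.
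\end{abstract}

\section{Introduction}

\subsection{Setting and main results}
Let $d\ge2$ and let $X$ be a stationary point process in $\R^d$, of intensity $1$, with $\E[X(B_1)^2]<\infty$. We write $\xi:=X-\Leb$ for its charge and $S$ for its spectral measure (Section \ref{sec:spec}). We consider three properties.

\begin{description}
\item[($\Coul$)] For $d=2$, the process has \emph{finite Coulomb energy} if $\int_{|k|\le1}|k|^{-2}\,dS(k)<\infty$. This is equivalent to the definition through electric fields, by \cite[Thm.~4 and Sec.~4]{HL}, which builds on \cite{SWY1}.

\item[($\HU$)] The process is \emph{hyperuniform of class I} if $\int_{\R^d}|k|^{-d-1}\,dS(k)<\infty$. This is the spectral form of the bound $\Var[X(B_R)]=O(R^{d-1})$.

\item[($\DLR$)] For $d=2$, the process satisfies the canonical Dobrushin--Lanford--Ruelle equations of the one-component plasma at some inverse temperature $\beta>0$ (Section \ref{sec:gibbs}).
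\end{description}

A \emph{Gibbs state} is a stationary planar process satisfying $\Coul$ and $\DLR$. Every bulk limit point of the finite plasma is one (Remark \ref{rem:limit}).

Huesmann and Lebl\'e \cite{HL} related $\Coul$ to the size of the number variance and to transport costs. Here we determine the \emph{law} of the fluctuations. Let $\I$ be the $\sigma$-field of translation-invariant events, let $\T_\ell$ be generated by the points outside $B_\ell$, and let $\T:=\bigcap_\ell\T_\ell$ be the tail. Our argument is the chain
\[
\Coul+\DLR\ \implies\ \HU+(\T=\I)\ \implies\ \text{Gaussian fluctuations given }\I .
\]

A \emph{domain} is a bounded open set $K$ with Lipschitz boundary. We denote its outer normal by $n_K$ and surface measure by $\sigma$. We call $K$ \emph{curved} if $|\widehat{1_K}(k)|\le C|k|^{-(d+1)/2}$. Balls are curved, and so are smooth convex bodies with positive Gaussian curvature \cite{Herz}. By van der Corput's lemma, so are planar domains bounded by finitely many smooth arcs whose curvature stays away from $0$.

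For $u$ bounded with compact support, the normalized charge is
\[
Q_R(u):=R^{-\frac{d-1}2}\int u(x/R)\,d\xi(x),\qquad Q_R(K):=Q_R(1_K).
\]
When $S$ has a density, still denoted by $S$, we set for unit vectors $n$ and domains $K,K'$
\begin{equation}\label{def:gamma}
\gamma(n):=\frac1\pi\int_0^\infty\frac{S(tn)}{t^2}\,dt,\qquad
\Sigma(K,K'):=\int_{\partial K\cap\partial K'}(n_K\cdot n_{K'})\,\gamma(n_K)\,d\sigma .
\end{equation}

\subsubsection*{Gaussian charge fluctuations at every temperature}

\begin{theorem}[$\Coul+\DLR\implies$ Gaussian fluctuations]\label{th:main}
Let $\beta>0$ and let $X$ be a Gibbs state. The spectral measure of almost every ergodic component of $X$ has a density. Let $\gamma$ and $\Sigma$ be the corresponding $\I$-measurable quantities \eqref{def:gamma}, and let $s:=\int_{\mathbb S^1}\gamma$. Then $\gamma\ge c$ and $s\le C$, where $c,C>0$ depend only on $\beta$, and the following holds as $R\to\infty$.
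\begin{enumerate}
\item Let $K_1,\dots,K_m$ be curved domains. Almost surely, the conditional law of $(Q_R(K_j))_{j\le m}$ given $\I$ converges to the centered Gaussian law with covariance $(\Sigma(K_i,K_j))_{i,j}$. The conditional covariances converge as well.
\item If the law of $X$ is rotation-invariant, the same holds for domains that are convex or have a $C^2$ boundary, for instance squares. In this case the conditional characteristic functions and covariances converge in $L^1$.
\end{enumerate}
In particular, in every Gibbs state,
\begin{equation}\label{eq:disk}
\frac{X(B_R)-\pi R^2}{\sqrt{sR}}\ \xrightarrow{\ \mathrm{law}\ }\ \mathcal N(0,1),\qquad \frac{\Var[X(B_R)]}{R}\longrightarrow\E[s],
\end{equation}
and $s$ is a constant if $X$ is ergodic.
\end{theorem}

There is no assumption on $\beta$ or on the decay of correlations, so the theorem also covers the ordered phases expected at low temperature. For the Ginibre process ($\beta=2$) one has $S(k)=1-e^{-|k|^2/4\pi}$, and we recover the known value $s=1$.

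\subsubsection*{From class I hyperuniformity to Gaussian fluctuations}
The main tool does not involve Gibbs measures.

\begin{theorem}[$\HU\implies$ Gaussian fluctuations given the tail]\label{th:clt}
Let $d\ge2$ and let $X$ satisfy $\HU$. Let $K_1,\dots,K_m$ be curved domains and $u=\sum_ja_j1_{K_j}$ with $a_j\in\R$. Then
\[
\E\Big[e^{i(Q_R(u)-\E[Q_R(u)|\T])}\,\Big|\,\T\Big]-e^{-\frac12\Var[Q_R(u)|\T]}\longrightarrow0\quad\text{in }L^1 .
\]
If $\T$ is trivial, then $S$ has a density, and $(Q_R(K_j))_j$ converges in law, with convergence of covariances, to the centered Gaussian vector with covariance $(\Sigma(K_i,K_j))_{i,j}$.
\end{theorem}

For the stationary lattice, all fluctuations are tail-measurable. Theorem \ref{th:clt} says that the tail is the only possible source of non-Gaussian behavior for a class I process.

\subsubsection*{Gibbs states are of class I and their tail is invariant}

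\begin{theorem}[$\Coul+\DLR\implies\HU+(\T=\I)$]\label{th:gibbs}
Let $X$ be a Gibbs state. With constants depending only on $\beta$:
\begin{enumerate}
\item $S(B_\kappa)\le C\kappa^4\log^2(2/\kappa)$ for $\kappa\le1$, and $\int|k|^{-3}dS\le C$.
\item $\T=\I$ up to null sets.
\item $dS(k)\ge c\,\frac{|k|^2}{1+|k|^2}\,dk$.
\end{enumerate}
\end{theorem}

\subsubsection*{Applications and open questions}
\begin{itemize}
\item At every temperature, ergodic Gibbs states are mixing, and their diffraction has neither Bragg peaks nor a singular continuous part. This follows from Theorem \ref{th:gibbs} and Lemma \ref{lem:spectrum}.
\item Disjoint domains that share part of their boundary have negatively correlated charges in the limit. If the boundaries meet in a set of zero length, the charges are asymptotically independent given $\I$.
\item We do not prove that limit points are ergodic, so $s$ may be random. One expects this to happen if two phases coexist.
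\item Our results concern infinite volume. For $N$ particles they apply when $N\to\infty$ along a convergent subsequence and then $R\to\infty$. We do not treat radii that grow like a power of $N$, and we obtain no rate of convergence.
\end{itemize}

\subsection{Spectral measures}\label{sec:spec}
We use $\hat f(k):=\int e^{-ik\cdot x}f(x)\,dx$. The measure $S$ is even, and for $f$ bounded with compact support
\[
\E[\xi(f)^2]=(2\pi)^{-d}\int|\hat f|^2\,dS .
\]
In the plane we will use the bound \cite[Lemma 4.1]{HL}
\begin{equation}\label{eq:tb}
\sup_aS(B_1(a))\le C\,\E[X(B_1)^2].
\end{equation}
Let $\rho_2$ be the reduced pair measure, defined by $\E\sum_{x\ne y\in X}\varphi(x,y)=\iint\varphi(y+z,y)\,dy\,\rho_2(dz)$. For $\varphi\in C_c^\infty$,
\begin{equation}\label{eq:rho2}
\int\varphi\,d\rho_2=\hat\varphi(0)-\varphi(0)+(2\pi)^{-d}\int\hat\varphi\,dS .
\end{equation}

A square-integrable function $F$ of the configuration generates a stationary field $F(x):=F(X-x)$. By the spectral theorem, $F(x)=\int e^{ik\cdot x}d\Pi(k)F$ for a projection-valued measure $\Pi$. The measure $\nu_F:=\|\Pi(\cdot)F\|_2^2$ has mass $\|F\|_2^2$, and for real $w\in L^1$
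\begin{equation}\label{eq:plancherel}
\Big\|\int w(x)F(x)\,dx\Big\|_2^2=\int|\hat w|^2\,d\nu_F .
\end{equation}
We call $F$ \emph{local} if it depends only on the points in some ball.

\subsection{Gibbs states of the plasma}\label{sec:gibbs}
Let $d=2$ and assume $\Coul$.

\subsubsection*{The potential}
Fix a smooth radial probability density $\eta$ supported in $B_1$, and put $\eta_P:=P^{-2}\eta(\cdot/P)$ for $P\ge1$. Let
\[
G:=\log|\cdot|,\qquad G_P:=G-G*\eta_P,\qquad h_P:=G_P*X .
\]
By Newton's theorem, $G_P$ vanishes outside $B_P$. The difference $G_P-G_1$ is smooth, with Fourier transform $-2\pi|k|^{-2}(\hat\eta(k)-\hat\eta(Pk))$.

By $\Coul$, \eqref{eq:tb} and dominated convergence, every derivative of order at least $1$ of $h_P-h_1$ converges in $L^2$ at each point as $P\to\infty$. By stationarity and Sobolev embedding, the supremum of the error over any fixed ball also tends to $0$ in $L^2$. This defines a potential $h=\lim h_P$, up to an additive constant. Its gradient is stationary, $h-h_P$ is smooth, and $\Delta h=2\pi\xi$.

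For an open disk $\Lambda$, let $h^\Lambda:=h-G*X_\Lambda$, where $X_\Lambda$ is the restriction of $X$. This function is smooth in $\Lambda$. It depends only on $X_{\Lambda^c}$, up to a constant, because $\nabla(G*\eta_P)\to0$ uniformly.

\begin{definition}
$X$ satisfies $\DLR$ if, for every disk $\Lambda$ centered at $0$ with integer radius, given $X_{\Lambda^c}$ and $X(\Lambda)=N$, the points in $\Lambda$ have a density proportional to $e^W$, where
\[
W(x_1,\dots,x_N):=\beta\sum_{i<j}\log|x_i-x_j|+\beta\sum_ih^\Lambda(x_i).
\]
\end{definition}

\begin{remark}[Limit points are Gibbs states]\label{rem:limit}
Consider the plasma of $N$ particles in a disk of area $N$, seen from a point of the bulk. It has limit points as $N\to\infty$ \cite{AS}. Lebl\'e \cite{LebDLR} proved that they are stationary and satisfy canonical DLR equations; see also \cite{BL}, where one step is corrected. They have intensity $1$, and smooth linear statistics have bounded variance under dilation, which gives $\Coul$; see \cite{Ser,LebDLR} and \cite[Sec.~3.4.1]{LR1}. Limits taken at the center of the disk are rotation-invariant.

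In \cite{LebDLR} the potential is defined through $\int G(x-y)\theta_P(y)\,d\xi(y)$, with $\theta_P$ a smooth cutoff at scale $P$. This leads to the same equations as ours. Indeed, for fixed $x$ the gradients of the two truncations differ by $\xi(g)$, where $g$ is supported in $B_{4P}$ and $|D^jg|\le CP^{-1-j}$ for $j\le2$. Hence
\[
\E|\xi(g)|^2\le C\int\min(P^2,P^{-2}|k|^{-4})\,dS,
\]
which tends to $0$ by $\Coul$, \eqref{eq:tb} and dominated convergence.
\end{remark}

\subsection{Connection with the literature}

\subsubsection*{Charge fluctuations}
Martin and Yalcin \cite{MY} derived surface-order Gaussian fluctuations for Coulomb systems from assumptions on the decay of truncated correlations of all orders. Lebowitz \cite{Lebo} described the joint law for adjacent regions. For $\beta=2$ the central limit theorem follows from the determinantal structure \cite{Sosh}. Covariances given by a signed common length appear in \cite{BS} for zeros of the Gaussian entire function, and in \cite{SWY2} for stationary processes with suitably decaying correlations.

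For general $\beta$, central limit theorems are known for \emph{smooth} test functions \cite{LS,BBNY,Ser}. These fluctuations are of order $1$ and do not see the boundary layer that produces \eqref{eq:disk}. For particle counts, Lebl\'e \cite{LebHU} proved that the variance is $o(R^2)$, and Lachi\`eze-Rey \cite{LR2} obtained $O(R)$ for limit points. Boursier and Lebl\'e \cite{BL} recently proved that a fluid phase exists. We know of no earlier limit law for the counts, and no exact asymptotics for their variance, valid at arbitrary temperature.

\subsubsection*{Central limit theorems without a mixing rate}
The approximation by conditionally centered variables goes back to Gordin \cite{Gor}. We combine it with Stein's method as in \cite{Bol,CJ}. Two results are close in spirit to Theorem \ref{th:clt}. Peligrad and Wu \cite{PW} need no mixing rate for the Fourier transform of a stationary sequence at almost every frequency. Maini and Nourdin \cite{MN} use the Fourier decay of a domain for functionals of Gaussian fields.

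Our observation is that, under $\HU$, the charge of a curved domain is approximately the integral of a stationary field $F$ over a boundary layer, and that such integrals are controlled by $\|F\|_2$ alone. Qualitative approximations of $F$ therefore suffice.

\subsubsection*{The ingredients of Theorem \ref{th:gibbs}}
Each item extends a known fact to all Gibbs states of finite energy.
\begin{itemize}
\item The first is known for limit points. Our proof moves one particle and applies a maximum principle, an idea used for minimizers in \cite{RNS}, following Lieb, and at positive temperature by Thoma \cite{Tho}.
\item The second is a Mermin--Wagner statement. It follows the method of \cite{Mer2,AJ} and is close to the translation-invariance theorem of \cite{LebDLR}.
\item The third is a version of Mermin's bound \cite{Mer1}.
\end{itemize}
We give complete proofs of all three.

\subsection{Notation, plan of the paper}
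We write $\|\cdot\|_q$ for the $L^q$ norm of a random variable. Constants may change from line to line.
\begin{itemize}
\item Section \ref{sec:clt} proves Theorem \ref{th:clt}.
\item Section \ref{sec:classI} proves the first item of Theorem \ref{th:gibbs}.
\item Section \ref{sec:tail} proves the other two items.
\item Section \ref{sec:end} deduces Theorem \ref{th:main}.
\end{itemize}

\section{From class I hyperuniformity to Gaussian fluctuations}\label{sec:clt}
In this section $d\ge2$ and $X$ satisfies $\HU$. We write $\E_\T$ for the conditional expectation given $\T$, and $Y^\circ:=Y-\E_\T Y$. Translations preserve the $\sigma$-field $\T$, so they commute with $\E_\T$.

To cover squares later, we allow the domains to be rotated at random. Let $K_1,\dots,K_m$ be domains and $u=\sum_ja_j1_{K_j}$. Let $\langle\cdot\rangle$ denote the average over a rotation $\vartheta$ drawn from some fixed law, and put $u^\vartheta:=u\circ\vartheta^{-1}$. We assume that
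\begin{equation}\label{eq:decay}
\big\langle|\widehat{u^\vartheta}(k)|^2\big\rangle\le C|k|^{-d-1}.
\end{equation}
This holds in two cases:
\begin{itemize}
\item the domains are curved and $\vartheta$ is the identity;
\item $\vartheta$ is uniform and each domain is convex or has a $C^2$ boundary. For such domains, $\int_{\mathbb S^{d-1}}|\widehat{1_K}(\lambda\theta)|^2d\theta\le C\lambda^{-d-1}$ by \cite{BHI}.
\end{itemize}
Put $u_R:=R^{-(d-1)/2}u^\vartheta(\cdot/R)$ and $Q:=Q_R(u^\vartheta)=\xi(u_R)$. By scaling, \eqref{eq:decay} gives
\begin{equation}\label{eq:decayR}
\big\langle|\hat u_R(k)|^2\big\rangle\le C|k|^{-d-1}\quad\text{for all }R\ge1,
\end{equation}
so $\langle\|Q\|_2^2\rangle\le C$.

\subsection{The spectrum away from the tail}
The next lemma is a version of the classical fact that Kolmogorov systems have Lebesgue spectrum.

\begin{lemma}\label{lem:spectrum}
If $F\in L^2$ and $\E_\T F=0$, then $\nu_F$ is absolutely continuous. In particular, $\E[F(0)F(x)]\to0$ as $|x|\to\infty$.
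\end{lemma}
\begin{proof}
Let $M:=F-\E[F|\T_\ell]$ and let $A\in L^2$ be local. For $|x|$ large, $A(x)$ is $\T_\ell$-measurable, so $\E[MA(x)]=0$. The cross-spectral measure of $M$ and $A$ thus has a compactly supported Fourier transform, and so it has a density.

Let $\mathcal Z\subset\R^d$ be Lebesgue-null. Then $\Pi(\mathcal Z)M$ is orthogonal to all local $A$, hence zero. As $\ell\to\infty$, $M\to F$ in $L^2$ by reverse martingale convergence, so $\Pi(\mathcal Z)F=0$. The last assertion is the Riemann--Lebesgue lemma.
\end{proof}

\subsection{The conditional central limit theorem}

\begin{proposition}\label{prop:clt}
Under \eqref{eq:decay}, as $R\to\infty$,
\[
\Big\langle\big\|\E_\T[e^{iQ^\circ}]-e^{-\frac12\E_\T[(Q^\circ)^2]}\big\|_1\Big\rangle\longrightarrow0 .
\]
\end{proposition}

\begin{proof}
Fix $\eps\in(0,1)$. Constants $C$ do not depend on $\eps$, $R$ or $\vartheta$. The $O(\cdot)$ terms may depend on $\eps$, but are deterministic and uniform in $\vartheta$.

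\paragraph{Step 1. A weight carried by the boundary.}
Fix a radial $\zeta\in C_c^\infty$ with $\hat\zeta>0$ everywhere, for instance the product of a Gaussian with the self-convolution of a radial bump. Set
\[
w:=(\Delta^d\zeta)*u_R,\qquad b(k):=(-|k|^2)^d\hat\zeta(k),\qquad\text{so that }\hat w=b\,\hat u_R .
\]
Since $\Delta^d\zeta$ has integral $0$, $w$ vanishes outside a fixed neighborhood of the dilated boundaries. Therefore
\begin{equation}\label{eq:w}
|w|\le CR^{-\frac{d-1}2},\qquad\Leb(\operatorname{supp}w)\le CR^{d-1}.
\end{equation}
By \eqref{eq:decayR}, $\langle|\hat w|^2\rangle\le Cb^2|k|^{-d-1}\le C$. With \eqref{eq:plancherel}, this gives the key estimate
\begin{equation}\label{eq:key}
\Big\langle\Big\|\int w(x)F(x)\,dx\Big\|_2^2\Big\rangle\le C\|F\|_2^2\qquad\text{for every }F\in L^2 .
\end{equation}

\paragraph{Step 2. Two approximations.}
By $\HU$, the measure $b^2|k|^{-d-1}dS$ is finite and $1/b$ is square-integrable for it. Fourier transforms of test functions are dense in $L^2$ of any finite measure. We can thus find a real even $f\in C_c^\infty$ with
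\[
\int|1-b\hat f|^2|k|^{-d-1}dS\le\eps^2 .
\]
The field generated by $\Psi:=\xi(f)$ satisfies $\int w\Psi=\xi(w*f)$. So \eqref{eq:decayR} gives $\langle\|Q-\int w\Psi\|_2^2\rangle\le C\eps^2$.

Truncate $\Psi$ to get a bounded $F$, depending only on the points in some ball $B_r$, with $\|F-\Psi\|_2\le\eps$. Then choose $\ell$ such that $\|\E[F|\T_\ell]-\E_\T F\|_2\le\eps$. Define
\[
M:=F-\E[F|\T_\ell],\qquad U:=\int w(x)F(x)\,dx,\qquad V:=\int w(x)M(x)\,dx .
\]
By \eqref{eq:key},
\begin{equation}\label{eq:approx}
\big\langle\|Q-U\|_2^2\big\rangle+\big\langle\|U^\circ-V\|_2^2\big\rangle\le C\eps^2 .
\end{equation}

\paragraph{Step 3. Stein's identity.}
Let
\[
U_x:=\int_{|y-x|\le\ell+r}w(y)F(y)\,dy,\qquad\Gamma:=\int w(x)M(x)U_x\,dx .
\]
By \eqref{eq:w}, $U_x=O(R^{-(d-1)/2})$. The variable $U^\circ-U_x$ depends only on the points outside $B_\ell(x)$, and $M(x)$ has mean zero given those points. Hence, for $t\in[0,1]$,
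\[
\E_\T\big[M(x)e^{itU^\circ}\big]=\E_\T\big[M(x)e^{itU^\circ}(1-e^{-itU_x})\big]=it\,\E_\T\big[M(x)U_xe^{itU^\circ}\big]+O(R^{1-d}).
\]
For the same reason, $\E_\T[M(x)U^\circ]=\E_\T[M(x)U_x]$. We integrate both identities against $w$ and use $\int|w|\le CR^{(d-1)/2}$:
\begin{equation}\label{eq:stein}
\E_\T[Ve^{itU^\circ}]=it\,\E_\T[\Gamma e^{itU^\circ}]+O(R^{-\frac{d-1}2}),\qquad\E_\T[VU^\circ]=\E_\T\Gamma .
\end{equation}

\paragraph{Step 4. $\Gamma$ is close to its conditional mean.}
For $|z|\le\ell+r$, put $A_z:=M(0)F(z)$ and $\alpha_z(x):=w(x)w(x+z)$. Then
\[
\Gamma^\circ=\int_{|z|\le\ell+r}\Big(\int\alpha_z(x)A_z^\circ(x)\,dx\Big)dz .
\]
By \eqref{eq:w}, $\int|\alpha_z|\le C$ and $|\alpha_z|\le CR^{1-d}$. The function $c_z(x):=\E[A_z^\circ(0)A_z^\circ(x)]$ is bounded uniformly in $z$, and tends to $0$ at infinity by Lemma \ref{lem:spectrum}. For every $L\ge1$,
\[
\Big\|\int\alpha_zA_z^\circ\Big\|_2^2\le C\sup_{|x|>L}|c_z(x)|+CL^dR^{1-d}\sup|c_z| .
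\]
Let $R\to\infty$ and then $L\to\infty$; here we use $d\ge2$. Dominated convergence in $z$ gives $\sup_\vartheta\|\Gamma^\circ\|_2\to0$.

\paragraph{Step 5. Conclusion.}
Let $\phi(t):=\E_\T[e^{itU^\circ}]$ and $\tau:=\E_\T[(U^\circ)^2]$. By \eqref{eq:stein}, for $t\in[0,1]$,
\[
|\phi'(t)+t\tau\phi(t)|\le\E_\T\big[|U^\circ-V|(1+|U^\circ|)\big]+\E_\T|\Gamma^\circ|+O(R^{-\frac{d-1}2}).
\]
Integrating the derivative of $e^{\tau t^2/2}\phi(t)$ shows that $|\phi(1)-e^{-\tau/2}|$ obeys the same bound. Replacing $U$ by $Q$ in both terms costs at most $\|Q-U\|_2(1+\|Q\|_2+\|U\|_2)$ in $L^1$.

We now take expectations, average over $\vartheta$, and use \eqref{eq:approx}, Step 4 and Cauchy--Schwarz. The $\limsup$ of the quantity in the statement is at most $C\eps$, and $\eps$ is arbitrary.
\end{proof}

\subsection{The limiting variance}
Write $v(u):=\sum_{i,j}a_ia_j\Sigma(K_i,K_j)$.

\begin{proposition}\label{prop:var}
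If $S$ has a density and \eqref{eq:decay} holds, then $\langle|\E[Q^2]-v(u^\vartheta)|\rangle\to0$.
\end{proposition}

\begin{proof}
Both $\E[Q^2]=(2\pi)^{-d}\int|\hat u_R|^2S$ and $v$ are linear in $S$. We regard them as functionals of an arbitrary even function $S$.

\paragraph{Step 1. Smooth densities.}
Let $S\in C_c^\infty(\R^d\setminus\{0\})$, and let $g$ be the Schwartz function with $\hat g=S/|k|^2$. Since $\nabla1_K=-n_K\sigma$,
\[
(2\pi)^{-d}\int|\hat u_R|^2S=\sum_{i,j}a_ia_j\int_{\partial K_i}n_{K_i}(x)\cdot\Big[R^{d-1}\int_{\partial K_j}g(R(x-y))\,n_{K_j}(y)\,d\sigma(y)\Big]d\sigma(x),
\]
where we omit $\vartheta$ from the notation. The bracket is uniformly bounded, because the boundaries are Lipschitz. It tends to $0$ if $x\notin\partial K_j$. At $\sigma$-almost every $x\in\partial K_j$ the boundary blows up to its tangent plane. There, with $n=n_{K_j}(x)$, the bracket tends to
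\[
n\int_{n^\perp}g\,d\sigma=\frac n{2\pi}\int_\R\hat g(tn)\,dt=\gamma(n)\,n .
\]
Also, $n_{K_i}=\pm n_{K_j}$ almost everywhere on $\partial K_i\cap\partial K_j$. Dominated convergence gives the result for such $S$.

\paragraph{Step 2. General densities.}
We have $v(u)=\int\gamma\,d\lambda_u$, where $\lambda_u$ is the symmetrized image of the measure $|\sum_ja_jn_{K_j}1_{\partial K_j}|^2\sigma$ under the normal map. By Step 1 and \eqref{eq:decayR}, for smooth $S\ge0$,
\[
\int\gamma\,d\langle\lambda_{u^\vartheta}\rangle\le C\int S|k|^{-d-1}dk=C\pi\int_{\mathbb S^{d-1}}\gamma .
\]
Taking $S$ to be a radial function times an angular one shows that $\langle\lambda_{u^\vartheta}\rangle$ has a bounded density. Both functionals are therefore bounded, on average over $\vartheta$ and uniformly in $R$, by $C\int|S||k|^{-d-1}dk$. Smooth functions are dense for this norm, which concludes the proof.
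\end{proof}

\begin{proof}[Proof of Theorem \ref{th:clt}]
The first assertion is Proposition \ref{prop:clt} with $\vartheta$ the identity. Suppose $\T$ is trivial. Lemma \ref{lem:spectrum} applies to $\xi(\zeta)$, whose spectral measure is $(2\pi)^{-d}\hat\zeta^2S$, so $S$ has a density. Propositions \ref{prop:clt} and \ref{prop:var} then give $\E[e^{iQ_R(u)}]\to e^{-v(u)/2}$ and $\E[Q_R(u)^2]\to v(u)$ for all coefficients $a_j$.
\end{proof}

\section{$\Coul$ plus $\DLR$ implies $\HU$}\label{sec:classI}
From now on $d=2$ and $X$ is a Gibbs state. Constants depend only on $\beta$, and on $q$ where indicated.

\subsection{Moving one particle}
For $x\in X$, let $v_x$ be the function $h-G(\cdot-x)$, normalized by $v_x(x)=0$. It is the potential created by the other particles and the background, and $\Delta v_x\ge-2\pi$.

\begin{lemma}\label{lem:move}
For every measurable $\varphi\ge0$,
\[
\E\sum_{x\in X}\int\varphi(x,y)e^{\beta v_x(y)}dy=\iint\varphi(x,y)\,dx\,dy .
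\]
\end{lemma}
\begin{proof}
By monotone convergence we may assume that $\varphi$ is supported in $\Lambda\times\Lambda$ for some disk $\Lambda$, and apply $\DLR$. Multiplying $e^{W(x_1,\dots,x_N)}$ by $e^{\beta v_{x_i}(y)}$ replaces $x_i$ by $y$ in $W$. Exchanging these two integration variables turns the left-hand side into $\E\sum_{y\in X}\int\varphi(x,y)\,dx$. The intensity is $1$, so this equals the right-hand side.
\end{proof}

\subsection{The potential has logarithmic increments}
Let $H:=\eta*h$. It is smooth, and $\Delta H=2\pi(\eta*X-1)$.

\begin{proposition}\label{prop:pot}
For all $q\ge1$ and $z\in\R^2$, $\|H(z)-H(0)\|_q\le C_q\log(2+|z|)$.
\end{proposition}

\begin{proof}\leavevmode
\paragraph{Step 1. A lower bound near the particles.}
Let
\[
Y:=\sum_{x\in X}(1+|x|)^{-3}\int\big(\eta(y)+1_{B_2(x)}(y)\big)e^{\beta v_x(y)}dy,\qquad Z:=\log(2+Y).
\]
By Lemma \ref{lem:move}, $\E[e^Z]\le C$. Fix $x\in X$ and put $\lambda:=Z+\log(2+|x|)$. Both $\int\eta e^{\beta v_x}$ and $\int_{B_2(x)}e^{\beta v_x}$ are at most $e^{3\lambda}$. Jensen's inequality gives
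\[
(\eta*v_x)(0)\le C\lambda,\qquad\int_{B_2(x)}(v_x)_+\le C\lambda .
\]
The function $v_x+\frac\pi2|\cdot-x|^2$ is subharmonic and vanishes at $x$, so $\int_{B_2(x)}v_x\ge-C$. It follows that $\int_{B_2(x)}|v_x|\le C\lambda$. In particular $(\eta*v_x)(z)\ge-C\lambda$ when $|z-x|\le1$. For such $z$,
\[
H(z)-H(0)=(\eta*v_x)(z)-(\eta*v_x)(0)+(\eta*G)(z-x)-(\eta*G)(-x)\ge-C\lambda .
\]
So there is a constant $A\ge1$ such that
\begin{equation}\label{eq:near}
H(z)-H(0)\ge-AZ-A\log(2+|z|)\qquad\text{whenever }\operatorname{dist}(z,X)\le1 .
\end{equation}

\paragraph{Step 2. The minimum principle.}
The variables $\sup_{B_1(j)}|\nabla H|$, $j\in\mathbb Z^2$, have the same law and a finite second moment. By Borel--Cantelli, $\nabla H(z)=o(|z|)$, and thus $H(z)=o(|z|^2)$ almost surely.

Let $\Phi(z):=A\log(4A+|z|^2)$. Then $\Delta\Phi\le1$ and $\Phi(z)\ge A\log(2+|z|)$. For $\delta\in(0,1)$, the function $H+\Phi+\delta|\cdot|^2$ attains its minimum at some point $z_*$. At this point $\Delta H(z_*)\ge-5>-2\pi$, so $(\eta*X)(z_*)>0$ and \eqref{eq:near} applies. The minimum is therefore at least $H(0)-AZ$. Letting $\delta\to0$,
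\[
H(z)-H(0)\ge-AZ-\Phi(z)\qquad\text{for all }z .
\]

\paragraph{Step 3. Conclusion.}
This bounds the negative part of $H(z)-H(0)$ in $L^q$. By stationarity, $H(0)-H(z)$ has the law of $H(-z)-H(0)$, which bounds the positive part.
\end{proof}

\begin{proof}[Proof of the first item of Theorem \ref{th:gibbs}]
Let $f\in C_c^\infty(B_r)$. Since $2\pi\,\xi(\eta*f)=\int(H-H(0))\Delta f$, Proposition \ref{prop:pot} gives
\begin{equation}\label{eq:smooth}
\|\xi(\eta*f)\|_2\le C\log(2+r)\int|\Delta f| .
\end{equation}
Taking $f\ge0$ equal to $1$ on $B_2$ shows that $\E[X(B_1)^2]\le C$. So the right-hand side of \eqref{eq:tb} depends only on $\beta$.

Now take $f=\eta_r$ with $r=1/\kappa$, so that $\int|\Delta f|=C\kappa^2$. For $|k|\le\kappa$, both $\hat\eta(k)$ and $\hat\eta(rk)$ are at least $\cos1$. Thus \eqref{eq:smooth} yields $S(B_\kappa)\le C\kappa^4\log^2(2/\kappa)$. Summing over dyadic $\kappa$, and using \eqref{eq:tb} for $|k|\ge1$, we get $\int|k|^{-3}dS\le C$.
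\end{proof}

\section{$\Coul$ plus $\DLR$ implies $\T=\I$}\label{sec:tail}

\subsection{Integration by parts}
Let $\psi$ be a smooth vector field with compact support in a disk $\Lambda$, and let $\Theta_t$ be its flow. We write $D_\psi$ for the derivative at $t=0$ when all the particles are moved by $\Theta_t$. For example, $D_\psi X(f)=X(\psi\cdot\nabla f)$.

Condition on $X_{\Lambda^c}$ and $X(\Lambda)$, and denote this conditional expectation by $\E_\Lambda$. Put
\[
L_t:=W\circ\Theta_t-W+\sum_i\log\det D\Theta_t(x_i),\qquad J_\psi:=-L_0' .
\]
The flow is smooth and bi-Lipschitz, so $\log(|\Theta_tx-\Theta_ty|/|x-y|)$ has $t$-derivatives bounded uniformly in $x\ne y$. Under the conditioning, $L_t$ and its first two derivatives are therefore bounded for $|t|\le1$.

Let $F$ be a smooth function of finitely many smooth, compactly supported linear statistics. A change of variables gives $\E_\Lambda[F]=\E_\Lambda[(F\circ\Theta_t)e^{L_t}]$. We differentiate once, and then twice with $F=1$:
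\begin{equation}\label{eq:ibp}
\E_\Lambda[D_\psi F]=\E_\Lambda[FJ_\psi],\qquad\E_\Lambda[J_\psi^2]=-\E_\Lambda\big[D_\psi^2W+X(\psi\cdot\nabla\dv\psi)\big].
\end{equation}

\subsection{The cost of a deformation}

\begin{proposition}\label{prop:score}
We have
\[
\E[J_\psi^2]\le C\int\Big(|k|^2|\hat\psi(k)|^2+\frac{|k\cdot\hat\psi(k)|^2}{|k|^2}\Big)dk .
\]
In particular, $\E[J_\psi^2]\le C\int|\nabla\psi|^2$ if $\dv\psi=0$.
\end{proposition}

\begin{proof}
The last term in \eqref{eq:ibp} contributes $\int(\dv\psi)^2$, which is within the claimed bound. It remains to estimate $\E[D_\psi^2W]$.

\paragraph{Step 1. Truncating the interaction.}
Let $W_P$ be the formal sum $\frac\beta2\sum_{x\ne y}G_P(x-y)$. Its derivatives along the flow are finite sums. With $\chi:=(\psi\cdot\nabla)\psi$,
\[
D_\psi^2W_P=\frac\beta2\sum_{x\ne y}\Big[D^2G_P(x-y):(\psi(x)-\psi(y))^{\otimes2}+\nabla G_P(x-y)\cdot(\chi(x)-\chi(y))\Big].
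\]
The summands are bounded, and vanish unless both points lie in a fixed bounded set. So $D_\psi^2W_P$ is integrable. Moreover,
\[
D_\psi^2W-D_\psi^2W_P=\beta\sum_x(\psi\cdot\nabla)^2(h-h_P)(x)-\beta\sum_{x,y}\psi(x)\cdot D^2(G*\eta_P)(x-y)\psi(y),
\]
where the last sum includes $x=y$. This tends to $0$ in $L^1$, by the construction of $h$ and the bound $|D^2(G*\eta_P)|\le CP^{-2}$. It is thus enough to bound $\E[D_\psi^2W_P]$ uniformly in $P$.

\paragraph{Step 2. Reduction to one Fourier mode.}
The term containing $\chi$ has mean zero, because $\int(\chi(y+z)-\chi(y))\,dy=0$. For the other term, Plancherel's formula gives
\[
\int(\psi(y+z)-\psi(y))^{\otimes2}dy=\frac2{(2\pi)^2}\int(1-\cos k\cdot z)\big[(\operatorname{Re}\hat\psi)^{\otimes2}+(\operatorname{Im}\hat\psi)^{\otimes2}\big]dk .
\]
It therefore suffices to prove that, for every unit vector $a$ and every $k\ne0$,
\begin{equation}\label{eq:mode}
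\Big|\int\partial_a^2G_P(z)\,(1-\cos k\cdot z)\,\rho_2(dz)\Big|\le C|k|^2+C\frac{(a\cdot k)^2}{|k|^2}.
\end{equation}

\paragraph{Step 3. Proof of \eqref{eq:mode}.}
Write $G_P=G_1+(G_P-G_1)$. Since $|D^2G_1(z)|\le C|z|^{-2}1_{|z|\le1}$, the first part contributes at most $C|k|^2\rho_2(B_1)\le C|k|^2$.

For the second part, apply \eqref{eq:rho2} to $\varphi(z):=\partial_a^2(G_P-G_1)(z)(1-\cos k\cdot z)$. We have $\varphi(0)=0$ and
\[
\hat\varphi(p)=m(p)-\frac{m(p+k)+m(p-k)}2,\qquad m(p):=2\pi\frac{(a\cdot p)^2}{|p|^2}\big(\hat\eta(p)-\hat\eta(Pp)\big).
\]
Since $m(0)=0$, we get $|\hat\varphi(0)|=|m(k)|\le C(a\cdot k)^2/|k|^2$.

It remains to bound $\int|\hat\varphi|\,dS$. Uniformly in $P\ge1$,
\[
|D^jm(p)|\le C|p|^{-j}(1+|p|)^{-3},\qquad j=0,1,2 .
\]
If $|k|\ge1$, the bound with $j=0$ and \eqref{eq:tb} give $\int|\hat\varphi|\,dS\le C\le C|k|^2$. If $|k|\le1$, we use $j=2$ for $|p|\ge2|k|$ and $j=0$ for $|p|\le2|k|$. In both ranges,
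\[
|\hat\varphi(p)|\le C|k|^2|p|^{-2}(1+|p|)^{-3}.
\]
Hence $\int|\hat\varphi|\,dS\le C|k|^2$ by $\Coul$ and \eqref{eq:tb}. The constant depends only on $\beta$, by Section \ref{sec:classI}.
\end{proof}

\subsection{End of the proof of Theorem \ref{th:gibbs}}

\begin{proof}[Proof of the second item]
Let $A$ be bounded and $\T$-measurable. Let $F=\Phi(X(f_1),\dots,X(f_m))$, with $f_j\in C_c^\infty(B_\ell)$ and $\Phi$ smooth, bounded and with bounded gradient. Such functions $F$ are dense in $L^2$, and their class is stable under translations.

Fix a unit vector $e$. Let $\psi_0$ be a smooth divergence-free field supported in $B_2$ and equal to $e$ on $B_1$, obtained by cutting off a linear stream function. For an integer $M\ge1$, put
\[
\psi(x):=\frac1M\sum_{j=1}^M\psi_0\big(x/(2^j\ell)\big).
\]
Then $\psi=e$ on $B_\ell$. The gradients of the summands live on disjoint annuli, so $\int|\nabla\psi|^2=\frac1M\int|\nabla\psi_0|^2$.

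We have $D_\psi F=-\partial_eF(x)|_{x=0}$, and $A$ depends only on the points outside any given disk. By \eqref{eq:ibp} and Proposition \ref{prop:score},
\[
\big|\partial_e\E[AF(x)]_{|x=0}\big|=\big|\E[AFJ_\psi]\big|\le C\|A\|_\infty\|F\|_\infty M^{-1/2}.
\]
Letting $M\to\infty$, this derivative is $0$. Applying this to the translates of $F$ shows that $\E[AF(x)]=\E[A(-x)F]$ does not depend on $x$. By density, $A$ is invariant. So $\T\subset\I$ up to null sets.

The converse inclusion holds for every stationary process. Let $A$ be bounded and invariant, and let $F$ be bounded and local with $\|A-F\|_2\le\eps$. Then $\|A-F(x)\|_2\le\eps$ for all $x$, and $F(x)$ is $\T_\ell$-measurable for $|x|$ large. Hence $A$ is $\T_\ell$-measurable up to a null set, for every $\ell$.
\end{proof}

\begin{proof}[Proof of the third item]
Let $f,g\in C_c^\infty$ be real, and apply \eqref{eq:ibp} with $F=\xi(f)$ and $\psi=\nabla g$. By Proposition \ref{prop:score},
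\[
\Big(\int\nabla f\cdot\nabla g\Big)^2=\E[\xi(f)J_\psi]^2\le C\int|\hat f|^2dS\,\int|k|^2(1+|k|^2)|\hat g|^2dk .
\]
Letting $g$ tend to $(1-\Delta)^{-1}f$ in the Sobolev space $H^2$ gives
\[
\int\frac{|k|^2}{1+|k|^2}|\hat f|^2dk\le C\int|\hat f|^2dS .
\]
By \eqref{eq:tb} this extends to all real Schwartz functions $f$. Both measures are even, so the claim follows.
\end{proof}

\section{Gaussian charge fluctuations: proof of Theorem \ref{th:main}}\label{sec:end}
Let $\int P_\omega\,d\mu(\omega)$ be the ergodic decomposition of the law of $X$, and let $S_\omega$ be the spectral measure of $P_\omega$.

\begin{lemma}\label{lem:components}
For $\mu$-almost every $\omega$, $P_\omega$ is a Gibbs state.
\end{lemma}
\begin{proof}
Since $S(\{0\})=0$, spatial averages of $X$ converge to $1$ in $L^2$. So almost every component has intensity $1$. It follows that $S=\int S_\omega\,d\mu(\omega)$, and almost every component satisfies $\Coul$.

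The limit defining $\nabla h$ holds almost surely along a subsequence, so the same $h$ serves for almost every $P_\omega$. Finally, invariant events are determined by $X_{\Lambda^c}$ up to null sets. Conditioning on $\I$ thus leaves the conditional law in $\Lambda$ unchanged, for each of the countably many disks in $\DLR$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
By Lemma \ref{lem:components} and Theorem \ref{th:gibbs}, almost every $P_\omega$ satisfies $\HU$ and has a trivial tail. By Theorem \ref{th:clt}, $S_\omega$ has a density. We choose the version $k\mapsto\limsup_{j\to\infty}S_\omega(B_{1/j}(k))/|B_{1/j}|$, which is measurable in $(\omega,k)$ and covariant under rotations. The first and third items of Theorem \ref{th:gibbs} give
\[
s=\frac1\pi\int|k|^{-3}dS_\omega\le C,\qquad\gamma(n)\ge c\int_0^\infty\frac{dt}{1+t^2}.
\]

\paragraph{Curved domains.}
The first item is Theorem \ref{th:clt} applied to $P_\omega$. For the disk, $\Sigma(B_1,B_1)=s$. The conditional variance of $Q_R(B_1)$ is at most $C$, by \eqref{eq:decayR} and Theorem \ref{th:gibbs}. So \eqref{eq:disk} follows by dominated convergence in $\omega$.

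\paragraph{Rotation-invariant states.}
Let $u$ be a linear combination of indicators of convex or $C^2$ domains, and let $\vartheta$ be uniform, so that \eqref{eq:decay} holds. For almost every $\omega$, Propositions \ref{prop:clt} and \ref{prop:var} show that the quantity
\[
\mathcal E_R(\omega,\vartheta):=\big|\E_\omega[e^{iQ_R(u^\vartheta)}]-e^{-\frac12v_\omega(u^\vartheta)}\big|+\big|\E_\omega[Q_R(u^\vartheta)^2]-v_\omega(u^\vartheta)\big|
\]
satisfies $\langle\mathcal E_R(\omega,\cdot)\rangle\to0$. By \eqref{eq:decayR} and Theorem \ref{th:gibbs}, this average is bounded uniformly in $\omega$ and $R$. Hence $\int\langle\mathcal E_R\rangle\,d\mu\to0$.

If the law of $X$ is rotation-invariant, rotations permute the ergodic components and preserve their distribution. Then $\int\mathcal E_R(\omega,\vartheta)\,d\mu(\omega)$ does not depend on $\vartheta$. It therefore tends to $0$ when $\vartheta$ is the identity, which is the second item.
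\end{proof}

\begin{thebibliography}{BBNY19}\small
\bibitem[AJ81]{AJ} A. Alastuey, B. Jancovici. Absence of strict crystalline order in a two-dimensional electron system. \emph{J. Stat. Phys.} 24 (1981).
\bibitem[AS21]{AS} S. Armstrong, S. Serfaty. Local laws and rigidity for Coulomb gases at any temperature. \emph{Ann. Probab.} 49 (2021).
\bibitem[BBNY19]{BBNY} R. Bauerschmidt, P. Bourgade, M. Nikula, H.-T. Yau. The two-dimensional Coulomb plasma: quasi-free approximation and central limit theorem. \emph{Adv. Theor. Math. Phys.} 23 (2019).
\bibitem[Bol82]{Bol} E. Bolthausen. On the central limit theorem for stationary mixing random fields. \emph{Ann. Probab.} 10 (1982).
\bibitem[BL26]{BL} J. Boursier, T. Lebl\'e. Existence of a fluid phase for the two-dimensional one-component plasma. arXiv:2611.17174.
\bibitem[BHI03]{BHI} L. Brandolini, S. Hofmann, A. Iosevich. Sharp rate of average decay of the Fourier transform of a bounded set. \emph{Geom. Funct. Anal.} 13 (2003).
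\bibitem[BS17]{BS} J. Buckley, M. Sodin. Fluctuations of the increment of the argument for the Gaussian entire function. \emph{J. Stat. Phys.} 168 (2017).
\bibitem[CJ98]{CJ} F. Comets, M. Jan\v zura. A central limit theorem for conditionally centred random fields with an application to Markov fields. \emph{J. Appl. Probab.} 35 (1998).
\bibitem[Gor69]{Gor} M. Gordin. The central limit theorem for stationary processes. \emph{Dokl. Akad. Nauk S.S.S.R.} 188 (1969).
\bibitem[Her62]{Herz} C. Herz. Fourier transforms related to convex sets. \emph{Ann. of Math.} 75 (1962).
\bibitem[HL24]{HL} M. Huesmann, T. Lebl\'e. The link between hyperuniformity, Coulomb energy, and Wasserstein distance to Lebesgue for two-dimensional point processes. arXiv preprint (2024).
\bibitem[LR25]{LR1} R. Lachi\`eze-Rey. Hyperuniform random measures, transport and rigidity. arXiv:2510.18392.
\bibitem[LR26]{LR2} R. Lachi\`eze-Rey. From smooth to discontinuous kernels: a variance transfer principle for hyperuniform processes. arXiv:2606.22940.
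\bibitem[Leb21]{LebHU} T. Lebl\'e. The two-dimensional one-component plasma is hyperuniform. arXiv:2104.05109.
\bibitem[Leb24]{LebDLR} T. Lebl\'e. DLR equations, number-rigidity and translation-invariance for infinite-volume limit points of the 2DOCP. arXiv:2410.04958.
\bibitem[LS18]{LS} T. Lebl\'e, S. Serfaty. Fluctuations of two dimensional Coulomb gases. \emph{Geom. Funct. Anal.} 28 (2018).
\bibitem[Leb83]{Lebo} J. L. Lebowitz. Charge fluctuations in Coulomb systems. \emph{Phys. Rev. A} 27 (1983).
\bibitem[MN24]{MN} L. Maini, I. Nourdin. Spectral central limit theorem for additive functionals of isotropic and stationary Gaussian fields. \emph{Ann. Probab.} 52 (2024).
\bibitem[MY80]{MY} Ph. A. Martin, T. Yalcin. The charge fluctuations in classical Coulomb systems. \emph{J. Stat. Phys.} 22 (1980).
\bibitem[Mer68a]{Mer1} N. D. Mermin. Exact lower bounds for some equilibrium properties of a classical one-component plasma. \emph{Phys. Rev.} 171 (1968).
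\bibitem[Mer68b]{Mer2} N. D. Mermin. Crystalline order in two dimensions. \emph{Phys. Rev.} 176 (1968).
\bibitem[PW10]{PW} M. Peligrad, W. B. Wu. Central limit theorem for Fourier transforms of stationary processes. \emph{Ann. Probab.} 38 (2010).
\bibitem[RNS15]{RNS} S. Rota Nodari, S. Serfaty. Renormalized energy equidistribution and local charge balance in 2D Coulomb systems. \emph{Int. Math. Res. Not.} (2015).
\bibitem[Ser23]{Ser} S. Serfaty. Gaussian fluctuations and free energy expansion for Coulomb gases at any temperature. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 59 (2023).
\bibitem[SWY23a]{SWY1} M. Sodin, A. Wennman, O. Yakir. The random Weierstrass zeta function I. \emph{J. Stat. Phys.} 190 (2023).
\bibitem[SWY23b]{SWY2} M. Sodin, A. Wennman, O. Yakir. The random Weierstrass zeta function II. \emph{J. Stat. Phys.} 190 (2023).
\bibitem[Sos02]{Sosh} A. Soshnikov. Gaussian limit for determinantal random point fields. \emph{Ann. Probab.} 30 (2002).
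\bibitem[Tho25]{Tho} E. Thoma. A maximum principle for the Coulomb gas: microscopic density bounds, confinement estimates, and high temperature limits. arXiv preprint (2025).
\end{thebibliography}
\end{document}
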